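\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\NRD}{\operatorname{NRD}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\BCK}{\operatorname{BCK}}
\newcommand{\BoolBCK}{\operatorname{BoolBCK}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ext}{\operatorname{ext}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
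\newtheorem{corollary}[theorem]{Corollary}

\title{Exact Exponents for CSP Non-redundancy\\ via Local Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-redundancy of a relation is the largest size of a CSP instance in which no constraint follows from the others. Brakensiek, Conlon, Guruswami, He, Nie, Sankar and Yu recently bounded it for several predicates using 2-query locally decodable codes. They asked for a general theory of such arguments, and for their limit.

We give such a theory over the real numbers. The central step in these arguments bounds the rank of a fixed polynomial evaluated on the constraints of a linear system. For every polynomial and every linear constraint, of any arity, we show that the largest possible rank on $n$ variables is $n^{\tau+o(1)}$, where $\tau$ is an explicit fractional transversal number. The proof rests on a structure theorem: on half of its constraints, the solutions of any such system are generated by local solutions, with only $n^{o(1)}$ of them on each cluster of constraints.

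As a consequence, we determine the non-redundancy exponent of every predicate defined by homogeneous linear equations and disequations on a large enough range of integers. We also prove the bound $n^{r/d+o(1)}$ for every relation of arity $r$ that lies in a real code of distance $d$. Finally, we show that each of $3/2, 2, 5/2,\dots$ is the exact exponent of a Boolean predicate.
\end{abstract}

\section{Introduction}

An instance of a constraint satisfaction problem (CSP) is \emph{non-redundant} if deleting any one of its constraints creates a new satisfying assignment. For a relation $R\subseteq D^r$ on a finite domain, $\NRD(R,n)$ denotes the largest number of constraints in a non-redundant instance on $n$ variables. This quantity was introduced by Bessiere, Carbonnel and Katsirelos~\cite{BCK20}. It is now known to govern sparsification~\cite{BG25} and streaming~\cite{SV26}, and it is closely tied to kernelization~\cite{CJP20}.

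The standard upper bound is the polynomial method of Jansen and Pieterse~\cite{JP19}. If $R$ is cut out by polynomials of degree $k$, then the constraints of a non-redundant instance give linearly independent polynomials, so there are $O(n^k)$ of them. This bound is always an integer power of $n$, whereas every rational number $\alpha\ge1$ is the exponent of some relation~\cite{BGJ25}.

The method can be sharpened when $R$ also satisfies linear equations, because the polynomials are then evaluated only on the solutions of a linear system. This idea is due to Brakensiek and Guruswami~\cite{BG25}. Brakensiek, Conlon, Guruswami, He, Nie, Sankar and Yu~\cite{BCG26} recast it in terms of locally decodable and locally correctable codes (LDCs and LCCs). Suppose that each of $m$ constraints imposes an equation $x+y+z=0$. The solutions then form a 2-query LCC, which after pruning has dimension $O(n^2/m)$. With polynomials of degree $k$ we get $m=O((n^2/m)^k)$, that is,
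\begin{equation}\label{eq:ldc}
m=O\big(n^{2k/(k+1)}\big).
\end{equation}

Two test cases have driven this line of work. The predicate $\BCK$ consists of the five non-identity permutations of $\{0,1,2\}$, and $\BoolBCK\subseteq\{0,1\}^9$ consists of the corresponding permutation matrices. In~\cite{BCG26}, the argument above gives $\NRD(\BCK,n)=O(n^{4/3})$, and a more elaborate version gives $\NRD(\BoolBCK,n)=O(n^{3/2}\log^{5/2}n)$. Combined with lower bounds from~\cite{BGJ26}, a third version gives two Boolean predicates with exponents in $[11/5,8/3]$ and $[11/5,13/5]$.

None of these upper bounds is matched by a lower bound. Each needs its own argument, and each depends on equations with only three terms. The authors of~\cite{BCG26} close by asking for a general theory of these tools, and for their limit.

\subsection{Our Contributions}

We answer this question over $\R$ by finding the exact exponent of the rank that such arguments bound.

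Fix a linear subspace $\cC\subseteq(\R^s)^r$, which we call the \emph{local code}, and a nonzero polynomial $p$ on $\cC$. A \emph{solution} of a hypergraph $E\subseteq[n]^r$ is a tuple $x$ of maps $x_1,\dots,x_r:[n]\to\R^s$ such that
\[
x(e):=(x_1(e_1),\dots,x_r(e_r))\in\cC\qquad\text{for all } e\in E.
\]
The solutions form a vector space $\Sol(E)$, and each edge $e$ gives a function $x\mapsto p(x(e))$ on it. Let $\rk(\cC,p,n)$ be the largest dimension of the span of these functions, over all $E\subseteq[n]^r$.

The support of $c\in\cC$ is $\supp c=\{j\in[r]:c_j\neq0\}$. For a family $\cF$ of nonempty subsets of $[r]$, the \emph{fractional transversal number} is
\[
\tau^*(\cF)=\min\Big\{\sum_{j=1}^r\theta_j\ :\ \theta_j\ge0,\ \ \sum_{j\in A}\theta_j\ge1\text{ for all }A\in\cF\Big\}.
\]
Writing $\partial_c$ for the derivative in direction $c$, we set
\[
\tau(\cC,p)=\max\big\{\tau^*(\supp c_1,\dots,\supp c_d)\ :\ d\ge0,\ c_1,\dots,c_d\in\cC,\ \partial_{c_1}\cdots\partial_{c_d}\,p\not\equiv0\big\}.
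\]

\begin{theorem}\label{thm:rank}
For every local code $\cC\subseteq(\R^s)^r$ and every nonzero polynomial $p$ on $\cC$, with $\tau=\tau(\cC,p)$,
\[
\Omega(n^{\tau})\le\rk(\cC,p,n)\le n^{\tau}\exp\Big(O\big((\log n)^{1-1/(2r)}\big)\Big).
\]
\end{theorem}

Proposition~\ref{prop:poly} turns Theorem~\ref{thm:rank} into an upper bound on non-redundancy. For rational data, it also gives a polynomial-time algorithm that finds an equivalent sub-instance of the same size. Our first application is a class of predicates for which the resulting bound is always tight. A disequation is a condition $x\notin\cD$, where $\cD$ is a linear subspace.

\begin{theorem}\label{thm:diseq}
Let $\cC\subseteq\R^r$ be a rational subspace. Let $\cD_1,\dots,\cD_k$, where $k\ge1$, be proper rational subspaces of $\cC$, none contained in another. For all sufficiently large $b$, the relation
\[
R=\big(\cC\setminus(\cD_1\cup\dots\cup\cD_k)\big)\cap\{-b,\dots,b\}^r
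\]
has $\NRD(R,n)=n^{\alpha+o(1)}$, where $\alpha=\max_i\tau^*(\{\supp c:c\in\cC\setminus\cD_i\})$.
\end{theorem}

For example, ``$x_1+\dots+x_r=0$ and not all $x_j$ vanish'' has exponent $r/2$. When $r=3$, the exponent in~\eqref{eq:ldc} for this predicate tends to $2$ as $b$ grows. Its analogue modulo $3$ is the predicate of~\cite{BG25} whose exponent was placed between $1.5$ and $1.6$.

Our second application concerns the Boolean domain.

\begin{theorem}\label{thm:bool}
For every integer $k\ge3$ there is a Boolean relation $T_k$ with $\NRD(T_k,n)=n^{k/2+o(1)}$.
\end{theorem}

To our knowledge, these are the first Boolean predicates with a non-integral exponent whose value is known. The relation $T_3$ has arity $15$, and its exponent lies strictly between $1$ and $2$.

Third, we obtain a bound that depends only on the distance of the local code. The \emph{distance} of an affine subspace of $(\R^s)^r$ is the least number of the $r$ coordinates in which two distinct points of it differ.

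\begin{corollary}\label{cor:dist}
Suppose that $R\subseteq D^r$ is contained in an affine subspace of distance $d$, after $D$ is embedded injectively in $\R^s$ in each coordinate. Then $\NRD(R,n)\le n^{r/d+o(1)}$. The exponent $r/d$ is best possible for all $1\le d\le r$.
\end{corollary}

The elementary bound, which uses that any $r-d+1$ coordinates determine the rest, has exponent $r-d+1$.

Finally, $\tau(\cC,p)\le1$ whenever $p$ is quadratic and the supports of any two nonzero vectors of $\cC$ meet. This special case covers both test predicates. It also covers a problem of Frick and Superdock~\cite{FS21}, who showed that the least number of vertices of a simplicial complex with fundamental group $\Z^d$ lies between $\Omega(d^{3/4})$ and $O(d)$.

\begin{corollary}\label{cor:quad}
Both $\BCK$ and $\BoolBCK$ have non-redundancy at most $n^{1+o(1)}$. A finite simplicial complex with fundamental group $\Z^d$ has at least $d^{2-o(1)}$ edges, and hence at least $d^{1-o(1)}$ vertices.
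\end{corollary}

\subsection{Our Techniques}

The bound~\eqref{eq:ldc} uses only the dimension of the solution space, and this dimension can be large. Take the variables to be the edges of a complete graph on $N$ vertices and the constraints to be its triangles. The solutions $x_{uv}=f(u)-f(v)$ form a space of dimension about $N=n^2/m$. However, this space has a very special generating set, with one generator for each vertex. Each generator involves only the triangles through its vertex, and only two of the three variables in each. A product of generators vanishes unless their vertices lie in a common triangle, so counting products becomes a problem about shadows of set systems.

\paragraph{Local bases.} We show that every instance looks like this, up to factors of $n^{o(1)}$ (Theorem~\ref{thm:structure}). For each set $I$ of coordinates, we partition the constraints into clusters. Each cluster carries $n^{o(1)}$ local solutions that use only the coordinates in $I$, and together these generate all solutions. Theorem~\ref{thm:rank} then follows from Taylor expansion and Shearer's inequality.

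\paragraph{Expansion and almost orthogonality.} We choose all the partitions at once by minimizing an entropy potential. Minimality makes each cluster a small-set expander, so the natural walks on it have few large eigenvalues. This is in the spirit of Arora, Barak and Steurer~\cite{ABS15}. We then use the principle behind Garland's method~\cite{Gar73}, that almost orthogonal subspaces are linearly independent. To apply it in every arity, we take the M\"obius transform of the projections onto sums of subspaces, as in the Efron--Stein decomposition, and show by induction on $|I|$ that its terms are close to having low rank on each cluster. Geometric clustering was used earlier for real 3-query LCCs by Dvir, Saraf and Wigderson~\cite{DSW17}.

\paragraph{Reweighting.} The induction needs each low-rank part to be spread evenly over its cluster, and this can fail. We repair it by lowering the weights of a small fraction of the constraints. Cohen, Lee, Musco, Musco, Peng and Sidford~\cite{CLM15} do this for the leverage scores of a single matrix. Our scores are not known to be monotone in the weights, so we use Brouwer's fixed point theorem.

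\section{Preliminaries}

\subsection{Notation, CSPs, and Non-redundancy}

Logarithms are natural unless a base is shown. Implied constants depend only on the fixed data: the local code, the polynomial and the relation. The norm of an operator is its operator norm, and $\|\cdot\|_F$ is the Frobenius norm.

An instance of $\CSP(R)$, for $R\subseteq D^r$, is a set $E\subseteq[n]^r$. An assignment $f:[n]\to D$ satisfies $e\in E$ if $(f(e_1),\dots,f(e_r))\in R$. The instance is non-redundant if every $e\in E$ has a \emph{witness}, that is, an assignment that satisfies all edges other than $e$ and does not satisfy $e$.

\begin{proposition}\label{prop:poly}
Let $R\subseteq D^r$, let $\varphi_1,\dots,\varphi_r:D\to\R^s$, and write $\varphi(t)=(\varphi_1(t_1),\dots,\varphi_r(t_r))$. Suppose that $\varphi(R)\subseteq\cC$, and let $Q=\varphi^{-1}(\cC)$. Suppose also that for each $t\in Q\setminus R$ there is a polynomial $p_t$ that vanishes on $\varphi(R)$ but not at $\varphi(t)$. Then
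\[
\NRD(R,n)\le rsn+\sum_{t\in Q\setminus R}\rk(\cC,p_t,n).
\]
\end{proposition}

\begin{proof}
Given an instance $E$, keep at most $rsn$ edges that already cut out $\Sol(E)$. For each $t\in Q\setminus R$, also keep edges whose functions $x\mapsto p_t(x(e))$ form a basis for the span of all these functions on $\Sol(E)$.

Suppose that $f$ satisfies the kept edges. Then $x_j=\varphi_j\circ f$ defines an element of $\Sol(E)$, so $f$ maps every edge into $Q$. Moreover, $p_t(x(e))=0$ for all $t$ and all $e\in E$. Hence $f$ satisfies every edge. If $E$ is non-redundant, every edge must therefore have been kept.
\end{proof}

For rational data, the kept edges can be found in polynomial time by Gaussian elimination. The proposition also applies when $\varphi(R)$ lies in a translate of $\cC$, since we may subtract a constant from each $\varphi_j$.

\subsection{Fractional Transversals}

We use the following form of Shearer's inequality.

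\begin{lemma}[\cite{FK98,AGM13}]\label{lem:shearer}
Let $Y$ be a finite set of $d$-tuples, and let $J_1,\dots,J_r\subseteq[d]$. Let $\theta_1,\dots,\theta_r\ge0$ satisfy $\sum_{j:\,i\in J_j}\theta_j\ge1$ for each $i\in[d]$. Then $|Y|\le\prod_j|Y_{J_j}|^{\theta_j}$, where $Y_J$ is the projection of $Y$ to the coordinates in $J$.
\end{lemma}

Our lower bounds use the product construction that shows this inequality to be tight. It was applied to non-redundancy in~\cite{BG25,BGJ25}.

\begin{lemma}\label{lem:product}
Let $A_1,\dots,A_d\subseteq[r]$ be nonempty and let $\tau=\tau^*(A_1,\dots,A_d)$. For every $n$ there are integers $L_i$ with $\prod_iL_i\ge2^{-d}n^\tau$, and distinct edges $e(z)\in[n]^r$ indexed by $z\in\prod_i[L_i]$, with the following property. For all $c_0,\dots,c_d\in\cC$ with $\supp c_i\subseteq A_i$ for $i\ge1$, and all functions $f_i:[L_i]\to\R$, there is a solution $x$ with
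\begin{equation}\label{eq:product}
x(e(z))=c_0+\sum_{i=1}^df_i(z_i)\,c_i\qquad\text{for all }z.
\end{equation}
\end{lemma}

\begin{proof}
By linear programming duality there are $y_i\ge0$ with $\sum_iy_i=\tau$ and $\sum_{i:\,j\in A_i}y_i\le1$ for each $j$. Put $L_i=\lfloor n^{y_i}\rfloor$. Let $e(z)_j\in[n]$ be an injective encoding of $(z_i)_{i:\,j\in A_i}$. The edges are distinct because each $A_i$ is nonempty. The $j$-th coordinate of the right side of~\eqref{eq:product} depends only on $e(z)_j$, so it defines $x_j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank}}

We deduce Theorem~\ref{thm:rank} from the following structure theorem, which is proved in Section~\ref{sec:structure}. A family of partitions $(\cP_I)$, indexed by the nonempty subsets $I$ of $[r]$, is \emph{nested} if $\cP_A$ refines $\cP_I$ whenever $A\subseteq I$. We write $\cP_j$ for $\cP_{\{j\}}$, and $\cP_I(e)$ for the block of $\cP_I$ that contains $e$.

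\begin{theorem}\label{thm:structure}
Fix $\cC\subseteq(\R^s)^r$. There is $\Lambda=\exp(O((\log n)^{1-1/(2r)}))$ such that the following holds for every $E\subseteq[n]^r$. There are a set $E'\subseteq E$ with $|E'|\ge|E|/2$, a nested family $(\cP_I)$ of partitions of $E$, and for each $I$ and each block $X\in\cP_I$ a linear space $W_{I,X}$ of maps $E'\to\cC$, with these properties.
\begin{enumerate}
\item For each $j\in[r]$, at most $\Lambda n$ blocks of $\cP_j$ meet $E'$.
\item $\dim W_{I,X}\le\Lambda$. Every $g\in W_{I,X}$ vanishes outside $X$ and has $\supp g(e)\subseteq I$ for all $e$.
\item For every $x\in\Sol(E)$, the map $e\mapsto x(e)$ on $E'$ belongs to $\sum_{I,X}W_{I,X}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We treat the two bounds in turn.

\paragraph{The lower bound.} Take $c_1,\dots,c_d$ attaining $\tau$, and $c_0\in\cC$ with $\partial_{c_1}\cdots\partial_{c_d}p(c_0)\ne0$. Apply Lemma~\ref{lem:product} with $A_i=\supp c_i$. Suppose that $\sum_z\alpha_z\,p(x(e(z)))=0$ for all solutions~\eqref{eq:product}. Fix $z^0$, and differentiate once with respect to each of the numbers $f_1(z^0_1),\dots,f_d(z_d^0)$ at $f=0$. Only the term $z=z^0$ survives, so $\alpha_{z^0}\,\partial_{c_1}\cdots\partial_{c_d}p(c_0)=0$. Thus all $\Omega(n^\tau)$ functions are linearly independent.

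\paragraph{The upper bound.} Deleting edges only enlarges the solution space. We may therefore assume that the functions $x\mapsto p(x(e))$, for $e\in E$, are linearly independent on $\Sol(E)$, and we must bound $|E|$. Apply Theorem~\ref{thm:structure}. By independence, the vectors $(p(x(e)))_{e\in E'}$ with $x\in\Sol(E)$ span $\R^{E'}$.

Fix a basis of each $W_{I,X}$. By property~3 and the Taylor expansion of $p$ at $0$, the space $\R^{E'}$ is spanned by the vectors
\begin{equation}\label{eq:taylor}
\big(\partial_{g_1(e)}\cdots\partial_{g_d(e)}\,p\,(0)\big)_{e\in E'},
\end{equation}
where $0\le d\le\deg p$ and each $g_i$ is a basis element of some $W_{I_i,X_i}$. Suppose that~\eqref{eq:taylor} is nonzero at $e$. Then $e\in X_1\cap\dots\cap X_d$. Since $\supp g_i(e)\subseteq I_i$, we also have $\tau^*(I_1,\dots,I_d)\le\tau$.

Fix such sets $I_1,\dots,I_d$, and let $Y$ be the set of tuples $(\cP_{I_1}(e),\dots,\cP_{I_d}(e))$ with $e\in E'$. Put $J_j=\{i:j\in I_i\}$. By nestedness, $\cP_j(e)$ determines the entries indexed by $J_j$, so $|Y_{J_j}|\le\Lambda n$. Lemma~\ref{lem:shearer} gives $|Y|\le(\Lambda n)^\tau$. Counting the nonzero vectors~\eqref{eq:taylor}, we obtain
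\[
|E|/2\le|E'|\le\sum_{d=0}^{\deg p}2^{rd}\Lambda^d(\Lambda n)^\tau.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

Let $m=|E|\le n^r$. If $\log m<4^r$, we may take all blocks to be single edges and use only the spaces $W_{[r],X}$. So assume that $\log m\ge4^r$, and put
\[
\eta=(\log m)^{-1/(2r)}\le\tfrac12,\qquad\ell=\lceil\eta^{-2}\rceil.
\]
We say that $A$ and $B$ \emph{split} $I$ if they are nonempty proper subsets of $I$ with $A\cup B=I$. They are allowed to overlap.

\subsection{Choosing the Partitions}

Let $\cQ_j$ be the partition of $E$ according to the vertex $e_j$. The entropy $H(\cP)$ of a partition is that of the block containing a uniformly random edge. Given a nested family, let $\bE_A$ be the operator on $\R^E$ that averages over the blocks of $\cP_A$. If $A\subseteq I$, then $\bE_A$ also acts on $\R^X$ for each block $X\in\cP_I$.

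\begin{lemma}\label{lem:partition}
There is a nested family $(\cP_I)$, with each $\cP_j$ refining $\cQ_j$, such that:
\begin{enumerate}
\item[(a)] $\sum_j\big(H(\cP_j)-H(\cQ_j)\big)\le2^r\eta\log m$;
\item[(b)] if $A$ and $B$ split $I$ and $X\in\cP_I$, then the trace of $(\bE_A\bE_B)^\ell$ on $\R^X$ is at most $\exp(O(\ell))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among nested families in which each $\cP_j$ refines $\cQ_j$, choose one that minimizes
\[
\sum_{j}H(\cP_j)-\eta\sum_{|I|\ge2}H(\cP_I).
\]
Comparison with the family in which $\cP_j=\cQ_j$ and all other partitions have one block gives~(a). For~(b), fix $A,B,I,X$. Probabilities, entropies and $L^q$ norms below refer to the uniform measure $\mu$ on $X$.

\paragraph{Small sets expand.} Let $F\subseteq X$ be a union of blocks of $\cP_A$, and let $G\subseteq X$ be a union of blocks of $\cP_B$. Put $S=F\cap G$, and suppose that $\gamma=\mu(S)>0$. Refining $\cP_C$ by the set $S$, for every nonempty $C\subseteq I$, gives another admissible family. By minimality,
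\[
\sum_{j\in I}H(1_S\mid\cP_j)\ge\eta H(1_S)\ge\eta\gamma\log(1/\gamma).
\]
For $j\in A$, the partition $\cP_j$ determines $1_F$. Hence
\[
H(1_S\mid\cP_j)\le H(1_S\mid1_F)\le\gamma\big(1+\log(\mu(F)/\gamma)\big).
\]
The same holds for $j\in B$, with $G$ in place of $F$. It follows that $(\eta/r)\log(1/\gamma)\le2+\log(\mu(F)\mu(G)/\gamma^2)$, and so
\begin{equation}\label{eq:sse}
\mu(F\cap G)\le8\,\big(\mu(F)\mu(G)\big)^\theta,\qquad\text{where }\theta=\frac1{2-\eta/r}.
\end{equation}
Note that $\theta\le2/3$ and $2\theta-1\ge\eta/(2r)$.

\paragraph{The walk mixes.} We derive a Nash-type inequality from~\eqref{eq:sse}. Let $f\ge0$ with $\|f\|_1=1$. Use $\mu(f>t)\le1/t$ for $t\le\|f\|_2^2$, and $\mu(f>t)\le\|f\|_2^2/t^2$ for larger $t$. This gives
\[
\int_0^\infty\mu(f>t)^\theta\,dt\le\Big(\frac1{1-\theta}+\frac1{2\theta-1}\Big)\|f\|_2^{2-2\theta}=O(\eta^{-1})\,\|f\|_2^{2-2\theta}.
\]
Suppose that $f$ is constant on the blocks of $\cP_A$, and let $g=\bE_Bf$. Applying~\eqref{eq:sse} to the level sets of $f$ and $g$, we get
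\[
\|g\|_2^2=\int fg\,d\mu=\int_0^\infty\!\!\int_0^\infty\mu(f>t,\,g>u)\,dt\,du\le O(\eta^{-2})\,\|f\|_2^{2-2\theta}\|g\|_2^{2-2\theta}.
\]
Since $(1-\theta)/\theta=1-\eta/r$, this says that
\[
\log\|g\|_2\le(1-\eta/r)\log\|f\|_2+O(\log(1/\eta)).
\]
The same holds with $A$ and $B$ exchanged.

Let $N=\cdots\bE_A\bE_B\bE_A$ be the alternating product with $\ell+1$ factors, and let $f_e=|X|\,1_{\{e\}}$. Iterating the last inequality $\ell$ times, starting from $\bE_Af_e$, gives
\[
\log\|Nf_e\|_2\le\exp(-\ell\eta/r)\log m+O\big(\eta^{-1}\log(1/\eta)\big)=O(\ell).
\]
Here we used $\ell\eta\ge1/\eta$ and $\log m=\eta^{-2r}$. Finally, $\tr(\bE_A\bE_B)^\ell=\tr N^{\mathsf T}N$ is the average of $\|Nf_e\|_2^2$ over $e\in X$.
\end{proof}

We fix these partitions for the rest of the section.

\subsection{Sums of Subspaces}\label{sec:sums}

Let $U_j$, for $j\in I\subseteq[r]$, be subspaces of a finite-dimensional real inner product space. For $A\subseteq I$, let $S_A=\sum_{j\in A}U_j$, and let $\Pi_A$ be the orthogonal projection onto $S_A$. Define
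\[
D_A=\sum_{C\subseteq A}(-1)^{|A\setminus C|}\Pi_C,\qquad Z_A=\Big\{(u_j)\in\bigoplus_{j\in A}U_j:\ \sum_{j\in A}u_j=0\Big\}.
\]
Then $D_\emptyset=0$ and $\Pi_A=\sum_{C\subseteq A}D_C$. The operator $D_A$ is symmetric, has norm at most $2^r$, and satisfies $D_A=D_A\Pi_A=\Pi_AD_A$. We regard $Z_A$ as a subspace of $Z_I$. Call an operator \emph{$(\lambda,\rho)$-small} if it is the sum of an operator of norm at most $\lambda$ and an operator of rank at most $\rho$.

\begin{lemma}\label{lem:sums}
There is $C_1=C_1(r)\ge1$ with the following property. Let $|I|\ge2$ and $0<\lambda<1/C_1$. Suppose that $D_AD_B$ is $(\lambda,\rho)$-small whenever $A$ and $B$ split $I$. Then:
\begin{enumerate}
\item[(a)] $\sum_{A\subsetneq I}Z_A$ has codimension at most $C_1\rho$ in $Z_I$;
\item[(b)] $D_I$ has at most $C_1\rho\log_2(1/\lambda)$ eigenvalues of absolute value greater than $2C_1\lambda$.
\end{enumerate}
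\end{lemma}

\begin{proof}
Let $\cY$ be the space of families $y=(y_A)_{A\subsetneq I}$ such that $y_A\in S_A$ and $\Pi_Cy_A=y_C$ for all $C\subseteq A$. We give it the norm $(\sum_A\|y_A\|^2)^{1/2}$. Define maps $\res:S_I\to\cY$ and $\ext:\cY\to S_I$ by
\[
\res(v)=(\Pi_Av)_{A\subsetneq I},\qquad\ext(y)=\sum_{B\subsetneq I}D_By_B.
\]
The map $\res$ is injective, because the spaces $U_j$ span $S_I$ and $|I|\ge2$.

\paragraph{An approximate inverse.} We claim that for every nonempty $A\subsetneq I$,
\begin{equation}\label{eq:identity}
D_A\ext(y)=D_Ay_A+\sum_{B:\ A,B\text{ split }I}D_AD_By_B.
\end{equation}
Group the terms of $\ext(y)$ according to $C=B\setminus A$. The group with $C=I\setminus A$ gives the last sum in~\eqref{eq:identity}. For any other $C$, we use $D_By_B=\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}y_{B'}$ to write the sum of the group as
\[
\sum_{A'\subseteq A}D_{C\cup A'}\,y_{C\cup A'}=\sum_{C'\subseteq C}(-1)^{|C\setminus C'|}\,y_{C'\cup A}.
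\]
Now $D_Ay_{C'\cup A}=D_A\Pi_Ay_{C'\cup A}=D_Ay_A$ for every $C'$. So this group contributes $D_Ay_A$ if $C=\emptyset$, and $0$ otherwise. This proves~\eqref{eq:identity}.

For $A\subsetneq I$ we have $\sum_{A'\subseteq A}D_{A'}y_{A'}=y_A$. Summing~\eqref{eq:identity} over the nonempty subsets of $A$ therefore shows that $\res\circ\ext=1+K$ on $\cY$, where
\[
(Ky)_A=\sum_{\emptyset\ne A'\subseteq A}\ \sum_{B:\ A',B\text{ split }I}D_{A'}D_By_B.
\]
For a suitable $C_1$, we thus have $\|K\|\le C_1$, and $\|Ky\|\le C_1\lambda\|y\|$ on a subspace of $\cY$ of codimension at most $C_1\rho$. The map $1+K$ is injective on this subspace. Hence $\res(S_I)$ has codimension at most $C_1\rho$ in $\cY$.

\paragraph{Proof of (a).} Let $u\in Z_I$ be orthogonal to $Z_A$ for all $A\subsetneq I$. The space $Z_A$ is the kernel of the sum map $\bigoplus_{j\in A}U_j\to S_A$, whose adjoint is the injective map $v\mapsto(\Pi_{\{j\}}v)_{j\in A}$. So there is a unique $y_A\in S_A$ with $\Pi_{\{j\}}y_A=u_j$ for all $j\in A$. By uniqueness, $y=(y_A)$ belongs to $\cY$ and depends linearly on $u$. If $y=\res(v)$, then $u_j=\Pi_{\{j\}}v$ for all $j\in I$, and so
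\[
\sum_j\|u_j\|^2=\Big\langle v,\sum_ju_j\Big\rangle=0.
\]
Thus the space of such $u$ embeds in $\cY/\res(S_I)$.

\paragraph{Proof of (b).} For $v\in S_I$ we have $\ext(\res v)=v-D_Iv$, and so $K\res(v)=-\res(D_Iv)$. Let $V\subseteq S_I$ be the span of the eigenvectors in question. Then $\res(V)$ is invariant under $K$, and the determinant of $K$ on it has absolute value at least $(2C_1\lambda)^{\dim V}$. On the other hand, all singular values of $K$ on $\res(V)$ are at most $C_1$, and all but at most $C_1\rho$ of them are at most $C_1\lambda$. The determinant therefore has absolute value at most $(C_1\lambda)^{\dim V}\lambda^{-C_1\rho}$. Comparing the two bounds gives~(b).
\end{proof}

\subsection{Reweighting the Constraints}\label{sec:weights}

Let $h=rs$, and choose linear maps $G_j:\R^s\to\R^h$ with $\cC=\{c:\sum_jG_jc_j=0\}$. Given a set $T\subseteq E$ and positive weights $w$ on $T$, consider the subspaces
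\[
U_j=\big\{(w(e)\,G_jf(e))_{e\in T}\ :\ f:E\to\R^s\text{ is constant on the blocks of }\cP_j\big\}\subseteq(\R^h)^T.
\]
Define $S_A$, $D_A$ and $Z_A$ from them as in Section~\ref{sec:sums}. If $A\subseteq I$, then each of these objects is a direct sum over the blocks of $\cP_I$.

Put $\lambda_a=(2^{r+3}C_1)^{a-r-1}$ for $1\le a\le r$. For nonempty $A$, the \emph{large part} of $D_A$ is
\[
M_A=\big(|D_A|-\lambda_{|A|}\big)_+^2,
\]
where the function is applied to the eigenvalues. We view $M_A$ as a $T\times T$ matrix whose entries $M_A(e,e')$ are $h\times h$ matrices. We measure how it is spread by the \emph{scores}
\[
\lev^T_A(e)=\tr M_A(e,e).
\]
For a sufficiently large constant $C_2=C_2(r)$, define
\[
\rho_1=h,\qquad\sigma_a=2^{r+3}\rho_a,\qquad\rho_{a+1}=(C_2\sigma_a)^{2\ell}.
\]
These sequences are increasing, and
\begin{equation}\label{eq:rho}
\log\rho_r=O(\ell^{r-1})=O\big((\log m)^{1-1/r}\big).
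\end{equation}
We say that $(T,w)$ is \emph{spread below level $a$} if $\lev_A^T(e)\le3\sigma_{|A|}/|\cP_A(e)|$ for all $e\in T$ and all $A$ with $1\le|A|<a$. Block sizes are always measured in $E$.

\begin{lemma}\label{lem:step}
Suppose that $(T,w)$ is spread below level $a$. Let $|I|=a$ and $X\in\cP_I$. Then $\sum_{e\in X\cap T}\lev_I^T(e)\le\rho_a$. If $a\ge2$, then on the block $X$ the space $\sum_{A\subsetneq I}Z_A$ has codimension at most $\rho_a$ in $Z_I$.
\end{lemma}

\begin{proof}
We restrict all operators to $X\cap T$. If $a=1$, then $D_I$ is a projection of rank at most $h$, and the claim follows. So let $a\ge2$, and let $A$ and $B$ split $I$.

The matrix $M_A$ is positive semidefinite and block diagonal with respect to $\cP_A$. Hence
\[
\|M_A(e,e')\|_F\le3\sigma_{a-1}\,\bE_A(e,e')
\]
for all $e,e'$, since $\|M_A(e,e')\|_F^2\le\lev_A^T(e)\lev_A^T(e')$. The same bound holds for $B$. Expanding the trace as a sum over closed walks and using Lemma~\ref{lem:partition}(b), we get
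\[
\tr(M_AM_B)^\ell\le(3\sigma_{a-1})^{2\ell}\exp(O(\ell)).
\]
The left side is the sum of the $2\ell$-th powers of the singular values of $M_A^{1/2}M_B^{1/2}$. So this operator is $(\lambda_{a-1},\rho)$-small, with $\rho=(O(\sigma_{a-1}))^{2\ell}$.

The operator $D_A$ differs from $\operatorname{sign}(D_A)M_A^{1/2}$ by at most $\lambda_{a-1}$ in norm. Likewise, $D_B$ differs from $M_B^{1/2}\operatorname{sign}(D_B)$ by at most $\lambda_{a-1}$. It follows that $D_AD_B$ is $(\lambda,\rho)$-small with $\lambda=2^{r+2}\lambda_{a-1}$. Since $2C_1\lambda=\lambda_a<1$, Lemma~\ref{lem:sums} applies. Part~(a) bounds the codimension by $C_1\rho$, and part~(b) gives $\tr M_I\le4^rC_1\rho\log_2(1/\lambda)$. Both bounds are at most $\rho_a$ if $C_2$ is large enough.
\end{proof}

The next lemma shows that giving edges a much smaller weight has almost the same effect as deleting them.

\begin{lemma}\label{lem:gap}
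There is a number $\Delta$, depending on $\cC$, $E$ and the partitions, with the following property. Let $w$ be positive weights on $E$. Let $T\subseteq E$ satisfy $w(e)\ge\Delta\,w(e')$ for all $e\in T$ and $e'\notin T$. Then $|\lev_A^T(e)-\lev_A^E(e)|\le1/m$ for all $A$ and all $e\in T$.
\end{lemma}

\begin{proof}
Fix a subspace $S\subseteq(\R^h)^E$. Write $wS$ for its image under multiplication by the weights, $S|_T$ for its restriction to $T$, and $S'$ for the set of its vectors that vanish on $T$. We claim that the projections onto $wS$ and onto $w(S|_T)\oplus wS'$ become arbitrarily close as $\Delta\to\infty$, uniformly in $w$ and $T$.

Suppose not, and take a sequence of counterexamples. We may assume that $T$ is fixed, and so is an ordering of the scalar coordinates by decreasing weight, in which those of $T$ come first. Choose a basis of $S$ in echelon form for this ordering, with leading entries $1$. Multiply each basis vector by $w$ and divide it by the weight of its leading coordinate. The resulting vectors are bounded, so they converge along a subsequence. Their limits are in echelon form and hence independent. If a vector has its leading coordinate in $T$, then its limit vanishes outside $T$. The restrictions to $T$ of these vectors form a basis of $w(S|_T)$, and the remaining vectors form a basis of $wS'$. So both subspaces have the same limit, a contradiction.

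Apply the claim to each of the spaces $S_C$ defined on $E$ with unit weights. It shows that the operator $D_A$ for $(E,w)$ is uniformly close to the direct sum of the operator $D_A$ for $(T,w)$ and an operator on $E\setminus T$. The lemma follows, since $D\mapsto(|D|-\lambda)_+^2$ is uniformly continuous on bounded sets of symmetric matrices of a given size.
\end{proof}

\begin{lemma}\label{lem:spread}
There are a set $T\subseteq E$ with $|T|\ge3m/4$ and positive weights $w$ such that $(T,w)$ is spread below level $r+1$.
\end{lemma}

\begin{proof}
We may take $\Delta>1$ in Lemma~\ref{lem:gap}.

\paragraph{A fixed point.} For $t\in[0,r]^E$, put $w(e)=\Delta^{-(m+1)t(e)}$. For $a\in[r]$ and $e\in E$, let $\chi_a(e)$ be the point of $[0,1]$ nearest to
\[
\max_{|A|=a}\ \frac{|\cP_A(e)|\,\lev_A^E(e)}{\sigma_a}\ -\ 1.
\]
The weights are positive, so all the projections depend continuously on $t$, and so does $\chi_a(e)$. By Brouwer's theorem there is $t\in[0,r]^E$ such that
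\begin{equation}\label{eq:fixed}
t(e)=\max_{a\in[r]}\ (r+1-a)\,\chi_a(e)\qquad\text{for all }e\in E.
\end{equation}
Thus an edge whose score is too large at a lower level is pushed to a smaller weight.

\paragraph{Cutting at gaps.} Let $1\le a\le r+1$. Since $t$ takes at most $m$ values, there is $\beta_a\in[r+1-a,\,r+2-a)$ such that $t$ takes no value in $(\beta_a,\beta_a+\frac1{m+1}]$. Put $T_a=\{e:t(e)\le\beta_a\}$. Lemma~\ref{lem:gap} applies to $T_a$.

If $e\in T_a$, then $t(e)<r+2-a$, so~\eqref{eq:fixed} gives $\chi_{a'}(e)<1$ for all $a'<a$. For $|A|<a$, we conclude that
\[
\lev_A^{T_a}(e)\le\frac{2\sigma_{|A|}}{|\cP_A(e)|}+\frac1m\le\frac{3\sigma_{|A|}}{|\cP_A(e)|}.
\]
So $(T_a,w)$ is spread below level $a$. We take $T=T_{r+1}$.

\paragraph{Few edges are lost.} Suppose that $t(e)>0$, and let $a$ attain the maximum in~\eqref{eq:fixed}. Then $t(e)\le r+1-a$, so $e\in T_a$. Also $\chi_a(e)>0$, so for some $I$ with $|I|=a$,
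\[
\lev_I^{T_a}(e)>\frac{\sigma_a}{|\cP_I(e)|}-\frac1m\ge\frac{\sigma_a}{2|\cP_I(e)|}.
\]
By Lemma~\ref{lem:step} for $T_a$, this inequality holds for at most $2\rho_a|X|/\sigma_a=|X|/2^{r+2}$ edges in each block $X\in\cP_I$. Summing over $X$ and $I$ shows that at most $m/4$ edges have $t(e)>0$. All other edges lie in $T$.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:structure}}

Take $(T,w)$ from Lemma~\ref{lem:spread}. Let $V_I$ be the space of maps $g:T\to\cC$ whose $j$-th coordinate is constant on the blocks of $\cP_j$ for $j\in I$, and is zero for $j\notin I$. Since $\cP_j$ refines $\cQ_j$, every solution of $E$ restricts to an element of $V_{[r]}$. Each $V_A$ with $A\subseteq I$ is a direct sum over the blocks of $\cP_I$.

If $|I|=1$, let $W_{I,X}$ be the summand of $V_I$ on the block $X$. It has dimension at most $s$.

If $|I|\ge2$, consider the map $g\mapsto(w\,G_jg_j)_{j\in I}$. It sends $V_A$ onto $Z_A$ for every nonempty $A\subseteq I$, and its kernel on $V_I$ is $\sum_{j\in I}V_{\{j\}}$. So it induces, block by block, an isomorphism
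\[
V_I\Big/\sum_{\emptyset\ne A\subsetneq I}V_A\ \cong\ Z_I\Big/\sum_{A\subsetneq I}Z_A.
\]
On each block $X\in\cP_I$, let $W_{I,X}$ be a complement of $\sum_{A\subsetneq I}V_A$ in $V_I$. By Lemma~\ref{lem:step}, it has dimension at most $\rho_r$. Induction on $|I|$ shows that the spaces $W_{I,X}$ together span $V_{[r]}$.

It remains to choose $E'$. The quantity $\sum_j\log(|\cQ_j(e)|/|\cP_j(e)|)$ is a sum of nonnegative terms. By Lemma~\ref{lem:partition}(a), its mean over $e\in E$ is at most $2^r\eta\log m$. So it is at most $2^{r+2}\eta\log m$ for at least $3m/4$ edges. Let $E'$ be the set of these edges that lie in $T$. Then $|E'|\ge m/2$, and each of the at most $n$ blocks of $\cQ_j$ contains at most $m^{2^{r+2}\eta}$ blocks of $\cP_j$ that meet $E'$.

Restrict the spaces $W_{I,X}$ to $E'$. Properties 1--3 hold for any $\Lambda\ge\max\{\rho_r,m^{2^{r+2}\eta}\}$. By~\eqref{eq:rho} and the choice of $\eta$, this maximum is $\exp(O((\log n)^{1-1/(2r)}))$. \qed

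\section{Proofs of the Applications}

\subsection{Equations and Disequations}

\begin{proof}[Proof of Theorem~\ref{thm:diseq}]
For the upper bound, let $\pi_i$ be a linear map on $\cC$ with kernel $\cD_i$. Put
\[
p_i(x)=\prod_v\big(\|\pi_ix\|^2-v\big),
\]
where $v$ runs over the nonzero values of $\|\pi_ix\|^2$ on $\cC\cap\{-b,\dots,b\}^r$. This polynomial vanishes on $R$ and is nonzero on $\cD_i$. Also $\partial_cp_i\equiv0$ for all $c\in\cD_i$, so $\tau(\cC,p_i)\le\alpha$. Since $\alpha\ge1$, Proposition~\ref{prop:poly} and Theorem~\ref{thm:rank} give $\NRD(R,n)\le n^{\alpha+o(1)}$.

For the lower bound, suppose that $\cD_1$ attains the maximum in the definition of $\alpha$. Let $A_1,\dots,A_d$ be the supports of the vectors in $\cC\setminus\cD_1$, and let $\cC_i=\{c\in\cC:\supp c\subseteq A_i\}$. We choose integer vectors $c_0\in\cD_1$ and $c_i\in\cC_i$ such that
\[
c_0+\sum_{i\in J}c_i\notin\cD_q\qquad\text{for all nonempty }J\subseteq[d]\text{ and all }q\in[k].
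\]
Each of these conditions excludes a proper subspace of the rational space $\cD_1\times\cC_1\times\dots\times\cC_d$. For $q=1$ this is because $\cC_i\not\subseteq\cD_1$, and for $q\neq1$ it is because $\cD_1\not\subseteq\cD_q$. So such vectors exist. Let $b\ge\sum_{i=0}^d\|c_i\|_\infty$.

Take the edges $e(z)$ of Lemma~\ref{lem:product}, with a separate set of $n$ variables for each coordinate. Given $z^0$, use the solution~\eqref{eq:product} in which $f_i(z_i)$ is $0$ if $z_i=z_i^0$ and $1$ otherwise. It assigns $c_0\notin R$ to the edge $e(z^0)$, and a tuple of $R$ to every other edge. So the instance is non-redundant, and it has $\Omega(n^\alpha)$ edges on $rn$ variables.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
Translate the affine subspace to a local code $\cC$. The embedding is injective, so interpolation supplies the polynomials required by Proposition~\ref{prop:poly}. The weights $\theta_j=1/d$ show that $\tau(\cC,p)\le r/d$ for every $p$. This gives the upper bound.

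For sharpness, let $\cC\subseteq\R^r$ consist of the evaluations at $1,\dots,r$ of the polynomials of degree at most $r-d$. This code has distance $d$, and every $d$-subset of $[r]$ is a support. Theorem~\ref{thm:diseq} with $k=1$ and $\cD_1=\{0\}$ gives exponent $r/d$.
\end{proof}

\subsection{Boolean Predicates}

For $a\in\{0,1\}^k$, let $\iota(a)$ be the Boolean tuple that lists the bits $a_1,\dots,a_k$, followed by the indicators
\[
y^{ij}_{uv}=\mathbf 1[a_i=u\text{ and }a_j=v]\qquad(i<j,\ \ u,v\in\{0,1\}).
\]
Define $T_k=\{\iota(a):a\ne(1,\dots,1)\}$. Its arity is $k+4\binom k2$.

\begin{proof}[Proof of Theorem~\ref{thm:bool}]
For the lower bound, take one constraint for each $z\in[L]^k$. In position $a_i$ it uses a variable named $(i,z_i)$, and in position $y^{ij}_{uv}$ it uses a variable named $(i,j,u,v,z_i,z_j)$. There are $O(L^2)$ variables and $L^k$ constraints. Given $z^0$, put $a_i(z)=\mathbf 1[z_i=z_i^0]$, and assign $\iota(a(z))$ to the constraint $z$. This is a well-defined assignment to the variables, and it violates only the constraint $z^0$.

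For the upper bound, consider the affine subspace given by
\[
\sum_{u,v}y^{ij}_{uv}=1,\qquad y^{ij}_{10}+y^{ij}_{11}=a_i,\qquad y^{ij}_{01}+y^{ij}_{11}=a_j\qquad(i<j).
\]
Its Boolean points are exactly the tuples $\iota(a)$. Among them, $p=a_1\cdots a_k$ is nonzero only at the point missing from $T_k$. Let $\cC$ be the space of directions of this subspace. It suffices to show that $\tau(\cC,p)\le k/2$.

We claim that if $i<j$, if $c\in\cC$ is nonzero at $a_i$, and if $c'\in\cC$ is nonzero at $a_j$, then the supports of $c$ and $c'$ meet. Suppose not. Then $c$ vanishes at $a_j$. So the $2\times2$ matrix of its entries at the positions $y^{ij}_{uv}$ has both column sums zero, and it is not the zero matrix. Hence it has a column with two nonzero entries. In the same way, the matrix of $c'$ has a row with two nonzero entries. A row and a column meet, which is a contradiction.

Now suppose that $\partial_{c_1}\cdots\partial_{c_d}p\not\equiv0$. Then $d\le k$, and we can pick distinct positions among $a_1,\dots,a_k$ at which $c_1,\dots,c_d$ are respectively nonzero. By the claim, their supports meet pairwise. If $d\ge2$, then for each pair we add weight $1/(d-1)$ to one common coordinate. This gives a fractional transversal of total weight $d/2\le k/2$. If $d\le1$, then weight $1$ suffices.
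\end{proof}

\subsection{Quadratic Polynomials}

\begin{proof}[Proof of Corollary~\ref{cor:quad}]
In each case we use a polynomial of degree two, and a local code in which the supports of any two nonzero vectors meet. Then $\tau\le1$.

For $\BCK$, map the three symbols to the standard basis of $\R^3$, and use the affine subspace $x+y+z=(1,1,1)$. The tuples that lie in it are the six permutations. The product $x_0y_1$ is nonzero only at the identity. Every nonzero direction has at least two of the three coordinates in its support.

For $\BoolBCK$, use the $3\times3$ matrices with all row and column sums equal to $1$, and the polynomial $x_{11}x_{22}$. The support of a nonzero direction contains a cycle of the graph $K_{3,3}$. Any two such cycles share a vertex, since each has at least four vertices. As the graph is $3$-regular, they share an edge.

Finally, consider a simplicial complex $\Sigma$ with $n$ edges, and order its vertices. Each triangle $v_0<v_1<v_2$ gives a constraint $(v_0v_1,v_1v_2,v_0v_2)$ on the edges. Let $\cC=\{(x,y,z)\in(\R^2)^3:x+y=z\}$, and let $p$ be the first entry of $x$ times the second entry of $y$. A pair of real $1$-cocycles is a solution, and $p$ evaluates their cup product on each triangle. By Theorem~\ref{thm:rank}, these cup products span a space of dimension at most $n^{1+o(1)}$. If $\pi_1(\Sigma)=\Z^d$, then $H^2(\Z^d;\R)$ injects into $H^2(\Sigma;\R)$. This space has dimension $\binom d2$ and is spanned by cup products of classes of degree one. Hence $\binom d2\le n^{1+o(1)}$.
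\end{proof}

\section{Conclusion}

We have determined the exponent that the polynomial method achieves over $\R$ in the presence of linear constraints. For the predicates of Theorems~\ref{thm:diseq} and~\ref{thm:bool}, this is the true exponent of non-redundancy. It is not the true exponent for every relation, since a real embedding does not see equations modulo a prime. Our bounds also carry a factor $n^{o(1)}$, so they do not decide which relations have exactly linear non-redundancy.

We end with two questions. First, does Theorem~\ref{thm:rank} hold over finite fields, with a suitable notion of derivative? This would show that the predicate of~\cite{BG25} modulo $3$ has exponent $3/2$. Our proof relies on inner products throughout, and we do not know a substitute for them.

Second, is every rational number greater than $1$ the exponent of a Boolean predicate? The proof of Theorem~\ref{thm:bool} uses that two directions always have a common coordinate. The three differences among three Boolean tuples never have one, so denominators larger than two seem to need a further idea.

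\end{document}
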